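\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\SFF}{\mathbf{SFF}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathbf R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
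\newcommand{\ov}{\overline}
\newcommand{\br}[1]{\langle #1\rangle}

\title{On the ramp and the plateau of the spectral form factor for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20}
\keywords{Spectral form factor, Wigner matrix, Heisenberg time, monoparametric ensemble}

\begin{document}

\begin{abstract}
The spectral form factor (SFF) of a chaotic quantum system is expected to follow a universal \emph{slope-dip-ramp-plateau} curve. For $N\times N$ Wigner matrices, Cipolloni, Erd\H os and Schr\"oder verified this for times $t\ll N^{5/11}$, a range that ends before the dip at $t\sim N^{1/2}$. We prove it for all $1\ll t\le N^{11/10-\epsilon}$. This covers the whole ramp, the crossover at the Heisenberg time $t\sim N$, and a polynomially long part of the plateau. The result holds in both symmetry classes, with no averaging in time, no energy filter and no smoothness of the entries. We also obtain all moments of the SFF, and show that after the dip it is exponentially distributed. In the same range, the single random parameter of the monoparametric ensemble produces the same law.
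\end{abstract}

\maketitle

\section{Introduction}

The energy levels of a chaotic quantum system repel each other at short distances and form a rigid array at long distances. The spectral form factor records both effects in one function of time. In this paper we determine this function for Wigner matrices, until after the time at which individual levels are resolved.

\subsection{The spectral form factor and its predicted shape}

For a Hermitian $N\times N$ matrix $H$ and $t>0$ one sets
\begin{equation}
\SFF(t):=|\br{e^{\ii tH}}|^2,\qquad \br{A}:=N^{-1}\Tr A .
\end{equation}
Suppose that the density of states is the semicircle $\rho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$. Its Fourier transform $e(t):=J_1(2t)/t=O(t^{-3/2})$ should then approximate the mean of $\br{e^{\ii tH}}$. For levels with unit mean spacing, Wigner--Dyson theory \cite{Me} gives the form factors
\begin{equation}\label{K}
K_2(\tau)=\min\{\tau,1\},\qquad
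K_1(\tau)=\begin{cases}2\tau-\tau\log(1+2\tau),&\tau\le1,\\ 2-\tau\log\frac{2\tau+1}{2\tau-1},&\tau\ge1,\end{cases}
\end{equation}
in the complex Hermitian ($\beta=2$) and real symmetric ($\beta=1$) classes. If different parts of the spectrum contribute independently, the variance of $\Tr e^{\ii tH}$ should be
\begin{equation}\label{sigma}
\sigma^2=\sigma_N(t)^2:=N\int_{-2}^2\rho(E)\,K_\beta\Big(\frac{t}{2\pi N\rho(E)}\Big)\dif E .
\end{equation}
We have $\sigma^2\sim t_*:=\min\{t,N\}$, and more precisely
\begin{equation}\label{sigmaasy}
\sigma^2=\frac{4t}{\pi\beta}\Big(1+O\Big(\frac tN\Big)\Big)\quad(t\le N),\qquad \sigma^2=N\Big(1+O\Big(\frac Nt\Big)\Big)\quad(t\ge N).
\end{equation}
The predicted curve $e(t)^2+\sigma^2/N^2$ first decays (the \emph{slope}) and reaches the \emph{dip} at $t\sim\sqrt N$. It then grows linearly (the \emph{ramp}) and saturates after the Heisenberg time $t\sim N$ (the \emph{plateau}). After the dip the SFF is not expected to be self-averaging \cite{Pr}.

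\subsection{Our results}

Cipolloni, Erd\H os and Schr\"oder \cite{CES} computed the mean of the SFF of a Wigner matrix for $t\ll N^{5/11}$ and its variance for $t\ll N^{5/17}$. They also treated the monoparametric ensemble $H^s=s_1H_1+s_2H_2$ of Gharibyan, Pattison, Shenker and Wells. Here two Wigner matrices are frozen and only $s\in S^1$ is random, and the full set of results in \cite{CES} requires $t\ll N^{1/4}$. All these times lie on the slope. On numerical grounds they conjectured that their formulas, and the Gaussianity of $\Tr e^{\ii tH}$, persist for $t\ll N$ \cite[Remarks 2.10 and 2.11]{CES}.

Under the same assumptions on the entries, we prove the following for $1\ll t\le N^{11/10-\epsilon}$.
\begin{itemize}
\item[(a)] For Wigner matrices, $\Tr e^{\ii tH}$ is asymptotically a complex Gaussian with mean $Ne(t)$ and variance \eqref{sigma}, in the sense of all moments. This proves the conjectured formulas for Wigner matrices and continues them through the Heisenberg time.
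\item[(b)] For a typical frozen pair $(H_1,H_2)$, the law of $\Tr e^{\ii tH^s}$ with respect to $s$ alone is the same Gaussian.
\end{itemize}

\subsection{Relations to previous mathematical results}

For the GUE the mean SFF is known from an identity of Br\'ezin and Hikami \cite{BH}. Forrester analysed this identity rigorously and extended it to the Laguerre ensemble \cite{F1,F2}. For such determinantal models a general central limit theorem (CLT) is also available \cite{So}. To our knowledge, the time scales of \cite{CES} have remained the best ones for the SFF of general Wigner matrices. Two further lines of work come close to the problem.

\subsubsection{Resolvent methods}
Time $t$ corresponds to spectral resolution $1/t$. The local law bounds the fluctuation of $\Tr e^{\ii tH}$ by about $t$, whereas its true size is $\sqrt t$. The missing cancellation between different energies was found in the bulk by He and Knowles \cite{HK}. They computed the covariance of two resolvent traces at resolution at least $N^{-1+\epsilon}$. This is the information needed for the ramp of an SFF filtered to the bulk, at times $t\le N^{1-\epsilon}$. It does not cover the spectral edges, and the underlying expansion gains nothing at resolution $1/N$.

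\subsubsection{Dyson Brownian motion techniques}
Local universality describes pairs of levels at a bounded number of spacings; for the monoparametric ensemble see \cite{CESq}. The SFF at a fixed time involves all $N^2$ pairs. Landon and Sosoe \cite{LS} bounded the variance of linear statistics at all frequencies, for test functions supported in the bulk and entries with a smooth density. Zhang \cite{Zh} recently treated Gaussian $\beta$-ensembles in the same way. These are upper bounds which lose a small power of the frequency, so they do not identify the SFF.

\subsection{Summary of the method}

We first assume that $H$ has a small Gaussian component and write $\Tr e^{\ii tH}$ as the final value of a martingale. This is close to the covariance representations in \cite{EY,Zh}. An exact formula shows that only a very short final time interval contributes to the quadratic variation. For $\beta=2$ the formula is due to Br\'ezin and Hikami \cite{BH}. We derive a real symmetric version from a Calogero--Sutherland identity of the kind studied in \cite{HL}; related supersymmetric formulas appear in \cite{GK}.

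The quadratic variation is then an average of local quantities, for which a law of large numbers suffices. Near the Heisenberg time we evaluate it by comparison with the circular ensembles. This step combines the entropy method of \cite{ESY}, the convexity of the log-gas in its gaps as in \cite{EHL}, and a change of variables in the spirit of \cite{BFG}.

Finally we remove the Gaussian component by moment matching \cite{TV}, in the self-consistent form of \cite{KY}. The usual bounds on the derivatives of $\Tr e^{\ii tH}$ are too weak for this. We show, by polynomial interpolation, that the derivatives inherit the square root cancellation of the trace itself.

\subsection*{Notations and conventions}

We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. The relations $f\ll g$ and $f\approx g$ mean $f/g\to0$ and $f/g\to1$ as $N\to\infty$. An event has \emph{very high probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec x$, or $X=O_\prec(x)$, if $|X|\le N^\xi x$ with very high probability for every $\xi>0$. The norm of $L^p(\Prob)$ is $\|\cdot\|_p$. A standard complex Gaussian $\Xi$ has $\E\Xi=\E\Xi^2=0$ and $\E|\Xi|^2=1$.

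\section{Statement of the main results}

We consider the two ensembles of \cite{CES}.

\begin{definition}\label{def:wig}
A \emph{Wigner matrix} is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) $N\times N$ matrix whose entries $h_{ab}$, $a\le b$, are independent and centred. The entries with $a<b$ have a common law with $\E|h_{ab}|^2=1/N$, and $\E h_{ab}^2=0$ if $\beta=2$. The diagonal entries have a common law of variance $2/(\beta N)$. The laws may depend on $N$, but $\E|\sqrt Nh_{ab}|^p\le C_p$ for every $p$. The letter $V$ always denotes a Wigner matrix with Gaussian entries (GOE or GUE).
\end{definition}

\begin{definition}\label{def:mono}
Let $H_1,H_2$ be independent Wigner matrices with the same $\beta$ and the same value of $\E|h_{12}|^4$. For $s\in S^1$ put $H^s:=s_1H_1+s_2H_2$. In the \emph{monoparametric ensemble}, $s$ is independent of $(H_1,H_2)$ and has a fixed law without atoms. Subscripts $s$ and $H$ indicate which randomness is averaged.
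\end{definition}

\subsection{Central limit theorem for the trace}

Put
\[
Y^s:=\frac{\Tr e^{\ii tH^s}-Ne(t)}{\sigma_N(t)} .
\]

\begin{theorem}\label{thm:clt}
Fix $\epsilon>0$ and $s^1,\dots,s^n\in S^1$ with $s^i\ne\pm s^j$ for $i\ne j$. Let $t=t_N$ be deterministic with
\begin{equation}\label{range}
1\ll t\le N^{11/10-\epsilon}.
\end{equation}
Then $(Y^{s^1},\dots,Y^{s^n})$ converges to a vector of independent standard complex Gaussians, in distribution and in all joint moments.
\end{theorem}

A single Wigner matrix is the case $n=1$, $s^1=(1,0)$.

\subsection{SFF for the two ensembles}

Define
\[
E_N(t):=e(t)^2+\frac{\sigma_N(t)^2}{N^2},\qquad S_N(t)^2:=2e(t)^2\frac{\sigma_N(t)^2}{N^2}+\frac{\sigma_N(t)^4}{N^4}.
\]
For $1\ll t\ll N$ these agree to leading order with the functions $E_{\rm wig}$ and $S_{\rm wig}^2$ of \cite{CES}.

\begin{theorem}[Wigner ensemble]\label{thm:wig}
For a Wigner matrix and $t$ as in \eqref{range},
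\[
\E\SFF(t)\approx E_N(t),\qquad \Var\SFF(t)\approx S_N(t)^2 .
\]
If also $t\gg\sqrt N$, then $N^2\SFF(t)/\sigma_N(t)^2$ converges in distribution and in all moments to an exponential variable of mean one.
\end{theorem}

Thus $\E\SFF(t)\approx4t/(\pi\beta N^2)$ for $\sqrt N\ll t\ll N$, and $\E\SFF(t)\approx1/N$ for $N\ll t\le N^{11/10-\epsilon}$. For $\beta=2$ the crossover is elementary:
\[
N\,\E\SFF(2\tau N)\to\frac2\pi\big(\tau\sqrt{1-\tau^2}+\arcsin\tau\big)\quad(0<\tau\le1),\qquad N\,\E\SFF(2\tau N)\to1\quad(\tau\ge1).
\]

\begin{theorem}[Monoparametric ensemble]\label{thm:mono}
For the monoparametric ensemble and $t$ as in \eqref{range},
\[
\E_H\E_s\SFF(t)\approx E_N(t),\qquad \E_H\Var_s\SFF(t)\approx S_N(t)^2,\qquad \Var_H\E_s\SFF(t)\ll S_N(t)^2 .
\]
Moreover $\E_sP(Y^s,\ov{Y^s})\to\E P(\Xi,\ov\Xi)$ in $L^2(\Prob_H)$ for every polynomial $P$. In particular, if $t\gg\sqrt N$ and $x>0$, then $\Prob_s(\SFF(t)>x\sigma_N(t)^2/N^2)\to e^{-x}$ in probability.
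\end{theorem}

\begin{remark}
We do not claim that the exponent $11/10$ is optimal. It comes only from the removal of the Gaussian component; for the GOE and GUE the proof works for $t\le N^C$ with any $C$. Some restriction on $t$ is necessary in general. If the entries take finitely many values, then $\E\SFF(t)$ is almost periodic and returns arbitrarily close to $1$.
\end{remark}

\begin{remark}
For $t\ll N^{1/4}$, \cite[Theorem 2.8]{CES} also gives the asymptotics of the subleading quantity $\Var_H\E_s\SFF(t)$. We prove that it remains subleading throughout \eqref{range}, but we do not determine its exact order.
\end{remark}

\subsection*{Outline}
Section~\ref{sec:method} reduces the theorems to a statement on Gaussian divisible matrices, Proposition~\ref{prop}. Section~\ref{sec:gd} proves that proposition, except for the evaluation of the quadratic variation near and after the Heisenberg time. This evaluation is done in Section~\ref{sec:heis}.

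\section{Comparison method}\label{sec:method}

Let $G(z)=(H-z)^{-1}$ and $m(z)=\int\rho(x)(x-z)^{-1}\dif x$. Let $q\colon[0,1]\to[-2,2]$ be the quantile function of $\rho$, and put $\gamma_k=q((k-\frac12)/N)$ and $\kappa_k=2-|\gamma_k|$. For a small $\xi>0$ define the convex set of \emph{rigid} configurations
\[
\cR:=\big\{\lambda_1\le\dots\le\lambda_N:\ |\lambda_k-\gamma_k|\le N^{\xi-1}\kappa_k^{-1/2}\text{ for all }k\big\}.
\]
For $\lambda\in\cR$ and any interval $I$,
\begin{equation}\label{count}
\#\{k:\lambda_k\in I\}=N\int_I\rho+O(N^\xi).
\end{equation}
Since $\xi$ is arbitrary, we absorb factors $N^{C\xi}$ into $\prec$ also in deterministic bounds on $\cR$.

We use three standard facts on Wigner matrices \cite{EYY,BK}. The ordered spectrum lies in $\cR$ with very high probability. The local law $\br{G(z)}-m(z)\prec(N|\Im z|)^{-1}$ holds simultaneously for $|\Im z|\ge N^{-1+\xi}$. All entries of the normalised eigenvectors are $O_\prec(N^{-1/2})$. The first and third facts give, simultaneously in $z$,
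\begin{equation}\label{Gab}
\max_{a,b}|G_{ab}(z)|\prec1+\frac1{N\dist(z,\spec H)} .
\end{equation}
We pass from resolvents to exponentials by the residue formula
\begin{equation}\label{line}
e^{\ii tH}=1-\frac1{2\pi\ii}\int_{\R-\ii\eta}e^{\ii tz}\Big(G(z)+\frac1z\Big)\dif z,\qquad t,\eta>0 .
\end{equation}
It also holds if $H$ is a number in the closed upper half plane.

\subsection{Gaussian divisible CLT}

Put
\begin{equation}\label{T}
T:=t^{-2/3}\quad\text{if }t\le N^{5/7},\qquad T:=N^{-2/5}\quad\text{if }t>N^{5/7}.
\end{equation}
The following is our main technical result.

\begin{proposition}\label{prop}
Fix $\epsilon>0$ and let $N^\epsilon\le t\le N^{1/\epsilon}$. Let $H_i=\sqrt{1-T}\,W_i+\sqrt T\,V_i$ for $i=1,2$, where $W_1,W_2,V_1,V_2$ are independent Wigner matrices and $V_1,V_2$ are Gaussian.
\begin{itemize}
\item[(a)] The conclusion of Theorem~\ref{thm:clt} holds.
\item[(b)] Fix $c>0$ and $k,p\ge1$. Let $A$ be a deterministic matrix in the symmetry class of $H^s$ with at most $k$ nonzero entries, each of modulus at most $N^{-c}$. Then, uniformly in $A$ and $s$,
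\[
\big\|\Tr e^{\ii t(H^s+A)}-Ne(t)\big\|_p\prec\sqrt{t_*}.
\]
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:clt}}

It suffices to prove convergence of the joint moments of degree at most $p$, for each fixed even $p$. We may decrease $\epsilon$ so that $\epsilon\le1/(10p)$. Passing to subsequences, we treat $t\le N^\epsilon$ and $t\ge N^\epsilon$ separately.

\subsubsection{Short times}
For $t\le N^\epsilon$ we apply \cite[Theorem 2.5]{CES}, with $\tau=1$, to smooth cutoffs of $e^{\pm\ii tx}$. It gives $\E\Tr e^{\ii tH^s}=Ne(t)+O(1)$, and Wick's rule for the centred traces up to an error $O(t^{2p}N^{-1/4})=o(1)$. In the Chebyshev basis, the pairing of $\Tr e^{\ii tH^s}$ with $\Tr e^{\mp\ii tH^r}$ in that rule is
\[
\frac2\beta\sum_{k\ge1}k\,(\pm s\cdot r)^kJ_k(2t)^2+O(1).
\]
This is $O(1)$ if $|s\cdot r|<1$. For $r=s$ we use $\sum kJ_k(2t)^2=2t/\pi+O(1)$ and $\sum(-1)^kkJ_k(2t)^2=O(1)$, see \cite[Lemma 2.12]{CES}. With \eqref{sigmaasy} this proves the claim. From now on $t\ge N^\epsilon$.

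\subsubsection{Moment matching}
Let $\chi$ be $(1-T)^{-3/2}$ with probability $(1-T)^3$, and $0$ otherwise. Then $\E\chi^2=1$, $\E\chi^3=(1-T)^{-3/2}$ and $\E\chi^4=1+O(T)$. Multiplying the independent entries of $H_i$ by independent copies of $\chi$ gives a Wigner matrix $W_i$. The entries of $\widehat H_i:=\sqrt{1-T}\,W_i+\sqrt T\,V_i$ and of $H_i$ have the same moments up to order three. Their fourth moments differ by $O(TN^{-2})$.

Under $\E^\theta$, $\theta\in[0,1]$, each independent entry is taken from $H_i$ with probability $\theta$ and from $\widehat H_i$ otherwise. The resulting matrices are Wigner matrices, uniformly in $\theta$. Put $\Lambda:=1+t/N$ and
\[
Y_\alpha:=\Lambda^{-|\alpha|}\partial^\alpha Y^s,\qquad \cN_k:=1+\sup_\theta\max_{s,\,|\alpha|\le k}\E^\theta|Y_\alpha|^p .
\]
Here $s\in\{s^1,\dots,s^n\}$, and $\partial^\alpha$ is any partial derivative in the real coordinates of the two matrices.

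\subsubsection{Bounds on derivatives}
Let $H$ be a Wigner matrix. Let $A$ be any complex matrix with $O(1)$ nonzero entries, each of modulus $O(N^{-\xi}/\Lambda)$. Let $\Gamma$ be the rectangle with vertices $\pm3\pm\ii/t$. The determinant $\det(1+AG(z))$ reduces to one of bounded size, so by \eqref{Gab} it is $1+o(1)$ on and outside $\Gamma$. Hence, with very high probability and simultaneously for all such $A$,
\begin{equation}\label{analytic}
\Tr e^{\ii t(H+A)}-\Tr e^{\ii tH}=-\frac t{2\pi}\oint_\Gamma e^{\ii tz}\log\det(1+AG(z))\dif z=O(t).
\end{equation}
Cauchy's estimates give $Y_\alpha\prec N^2$. This bound is uniform when one entry is changed by $O_\prec(N^{-1/2})$. On exceptional events we use the deterministic bound $|\partial^\alpha\Tr e^{\ii tH}|\le N(2t)^{|\alpha|}$. In particular, for every fixed $k$ and large $N$,
\begin{equation}\label{crude}
\cN_k\le N^{3p}.
\end{equation}

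At $\theta=0$ we claim the sharp bound
\begin{equation}\label{sharp0}
\E^0|Y_\alpha|^p\prec1\qquad\text{for every fixed order }|\alpha| .
\end{equation}
Let $\phi(a)$ be the value of $Y^s$ after a vector $a$ is added to the coordinates that occur in $\alpha$. By \eqref{analytic}, $\phi$ is holomorphic and bounded by $N^2$ on the polydisc of radius $N^{-\xi}/\Lambda$. On the polydisc of radius $\varrho=N^{-2\xi}/\Lambda$ it therefore differs by $O(1)$ from its Taylor polynomial of degree $d=|\alpha|+\lceil2/\xi\rceil$. A polynomial of degree $d$ is determined by its values on a grid with $d+1$ points in each direction. Equivalence of norms gives
\[
\varrho^{|\alpha|}|\partial^\alpha\phi(0)|\lesssim1+\max\big\{|\phi(a)|:\ a_j\in\{0,\varrho/d,2\varrho/d,\dots,\varrho\}\text{ for all }j\big\}.
\]
The grid consists of $O(1)$ real deterministic points. Proposition~\ref{prop}(b) applies at each of them, and \eqref{sharp0} follows since $\xi$ is arbitrary.

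\subsubsection{Removal of the Gaussian component}
Let $F$ be a product of at most $p$ factors $Y_\alpha$ or $\ov{Y_\alpha}$ with $|\alpha|\le k$. A derivative of $F$ of order $j$ is $\Lambda^j$ times a sum of $O(1)$ such products, with $k+j$ in place of $k$.

The derivative $\frac{\mathrm d}{\mathrm d\theta}\E^\theta F$ is a sum over $O(N^2)$ entries. Each summand is the change of $\E^\theta F$ when that entry is switched from $\widehat h$ to $h$. We expand $F$ in this entry around $0$, to order $j_0=5p+10$. The terms of order at most three cancel. A term of order $j\ge4$ is a difference of moments times the expectation of a $j$-th derivative of $F$, evaluated with the entry set to $0$. The difference of moments is $O(TN^{-2})$ for $j=4$ and $O(N^{-j/2})$ for $j\ge5$.

We expand that derivative again, to total order $j_0$, around the actual value of the entry. This value is $O_\prec(N^{-1/2})$, which is much smaller than $1/\Lambda$. By H\"older's inequality, the terms of this second expansion have expectation $O(\Lambda^j\cN_{k+j_0})$. The Taylor remainders contribute $O_\prec(N^{2p}(\Lambda/\sqrt N)^{j_0+1})=O(N^{-4})$ per entry. Using \eqref{range} and \eqref{T} we get
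\begin{equation}\label{gft}
\Big|\frac{\mathrm d}{\mathrm d\theta}\E^\theta F\Big|\lesssim\big(T\Lambda^4+N^{-1/2}\Lambda^5\big)\cN_{k+j_0}\lesssim N^{-\epsilon/2}\cN_{k+j_0}.
\end{equation}

Take $F=|Y_\alpha|^p$ and use \eqref{sharp0}. This gives $\cN_k\lesssim N^\xi+N^{-\epsilon/2}\cN_{k+j_0}$. After $\lceil6p/\epsilon\rceil$ iterations, \eqref{crude} yields $\cN_k\prec1$ for every $k$. Now \eqref{gft} with $k=0$ shows that the joint moments of the $Y^{s^i}$ under $\E^1$ and $\E^0$ differ by $o(1)$. Proposition~\ref{prop}(a) completes the proof. \qed

\subsection{Proof of Theorems~\ref{thm:wig} and~\ref{thm:mono}}

With the real number $x_N:=Ne(t)/\sigma$ we have
\begin{equation}\label{square}
N^2\sigma^{-2}\SFF(t)=x_N^2+2x_N\Re Y^s+|Y^s|^2 .
\end{equation}
By Theorem~\ref{thm:clt} this has mean $x_N^2+1+o(1+|x_N|)$ and variance $2x_N^2+1+o(1+x_N^2)$. Also $x_N\to0$ if $t\gg\sqrt N$. This proves Theorem~\ref{thm:wig}.

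Each $H^s$ is a Wigner matrix with moment bounds independent of $s$. The moments of a single $Y^s$ therefore converge uniformly in $s$. Let $r$ be an independent copy of $s$, so that $r\ne\pm s$ almost surely. With $P_s:=P(Y^s,\ov{Y^s})-\E P(\Xi,\ov\Xi)$, Theorem~\ref{thm:clt} and dominated convergence give
\[
\E_H|\E_sP_s|^2=\E_s\E_r\E_HP_s\ov{P_r}\to0 .
\]
Applied to the last two terms of \eqref{square}, this shows $\Var_H\E_s\SFF\ll S_N^2$. The mean and the total variance of \eqref{square} are as before, and the total variance equals $\E_H\Var_s+\Var_H\E_s$. The last assertion holds because the Gaussian law is determined by its moments. \qed

\section{Central limit theorem for Gaussian divisible matrices}\label{sec:gd}

We now prove Proposition~\ref{prop}. For a deterministic $H_0$ in the symmetry class of $V$, with eigenvalues $w_1,\dots,w_N$, put
\[
g_u(H_0):=\E e^{\ii t(H_0+\sqrt uV)},\qquad R_u(H_0):=\Tr g_u(H_0),\qquad \nu:=\frac uN,\qquad\delta:=t\nu .
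\]
By the invariance of $V$, the matrix $g_u(H_0)$ is diagonal in any eigenbasis of $H_0$. Its diagonal entries are $g_{u,k}=(\ii t)^{-1}\partial_{w_k}R_u$, and $|g_{u,k}|\le1$.

\subsection{An exact formula and a decay estimate}

\begin{lemma}\label{lem:exact}
Let $\mu_2$ be the unit mass at $0$, and let $\mu_1(\mathrm dv)=\delta^2(\delta^2+v)^{-2}e^{-v/(2\nu)}\dif v$ on $(0,\infty)$. Then
\begin{equation}\label{exact}
R_u(H_0)=\frac{e^{-t\delta/2}}{\ii\delta}\int F(\delta,v)\,\mu_\beta(\mathrm dv),\qquad F(\delta,v):=\oint\frac{\mathrm dz}{2\pi\ii}\,e^{\ii tz}\prod_{j=1}^N\frac{z-w_j+\ii\delta}{\sqrt{(z-w_j)^2-v}} .
\end{equation}
The contour encloses all cuts $[w_j-\sqrt v,w_j+\sqrt v]$, and each root behaves like $z$ at infinity.
\end{lemma}

\begin{proof}
In this proof $N$ and $t$ are fixed. As a function of $\nu$ and $H_0$, the left side is the unique polynomially bounded solution of a heat equation with initial value $\Tr e^{\ii tH_0}$. On functions of the eigenvalues this equation reads
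\[
\partial_\nu R=\mathcal LR,\qquad\mathcal L=\frac1\beta\sum_j\partial_{w_j}^2+\sum_{j\ne k}\frac1{w_j-w_k}\partial_{w_j}.
\]
We check that the right side has the same properties.

Take the contour at distance one from the convex hull of the cuts. This shows that $F$ is smooth in $(\delta,v,H_0)$, with polynomially bounded derivatives. It also shows $F=\ii\delta\Tr e^{\ii tH_0}+O(\delta^2+v)$, with a polynomially bounded constant. As $\nu\to0$, the mass of $\mu_1$ tends to $1$, and $\delta^{-1}\int(\delta^2+v)(1+v)^C\mu_1(\mathrm dv)=O(\nu|\log\nu|)$. The growth condition and the initial value follow.

For the equation, consider $\Psi=\prod_a\det(z_a-H_0)^{c_a}$ with $c_a\in\{1,-\beta/2\}$, and put $S_a=\sum_j(z_a-w_j)^{-1}$. Partial fractions give
\[
\frac{\mathcal L\Psi}\Psi=\sum_a\Big[\frac{c_a-c_a^2}\beta S_a'-\frac{c_a}2(S_a^2+S_a')\Big]+\frac2\beta\sum_{a<b}c_ac_b\frac{S_b-S_a}{z_a-z_b}.
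\]
For both values of $c_a$ the total coefficient of $S_a'$ is $-1/2$. Since $\partial_{z_a}\Psi=c_aS_a\Psi$, we obtain
\[
\mathcal L\Psi=\Big[-\sum_a\frac{\partial_{z_a}^2}{2c_a}+\frac2\beta\sum_{a<b}\frac{c_a\partial_{z_b}-c_b\partial_{z_a}}{z_a-z_b}\Big]\Psi .
\]
Take $z_0=z+\ii\delta$ with $c_0=1$. For $\beta=2$ add $z_1=z$ with $c_1=-1$. For $\beta=1$ add $z_{1,2}=z\pm\sqrt v$ with $c_{1,2}=-1/2$. Under the contour integral $\partial_z$ becomes $-\ii t$, and the change of variables gives
\begin{align*}
\mathcal LF&=\Big[-\frac{t^2}2+t\partial_\delta-\frac t\delta\Big]F&&(\beta=2,\ v=0),\\
\mathcal LF&=\Big[-\frac{t^2}2+t\partial_\delta+2\partial_vv\partial_v-\frac{2t\delta+4v\partial_v}{\delta^2+v}\Big]F&&(\beta=1).
\end{align*}
As $\delta=t\nu$, the term $t\partial_\delta F$ is the $\nu$-derivative of $F$. The case $\beta=2$ follows at once.

For $\beta=1$ the right side of \eqref{exact} is $-\ii t\int_0^\infty kF\dif v$, where $k=\nu e^{-t^2\nu/2-v/(2\nu)}(\delta^2+v)^{-2}$. We integrate by parts in $v$; the boundary terms at $0$ vanish because they carry a factor $v$. It remains to verify
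\[
\partial_\nu k=-\frac{t^2}2k-\frac{2t\delta}{\delta^2+v}k+\partial_v\Big[2v\Big(\partial_vk+\frac{2k}{\delta^2+v}\Big)\Big].
\]
The square bracket equals $-vk/\nu$. Both sides are therefore equal to $k\big(\frac1\nu-\frac{t^2}2+\frac v{2\nu^2}-\frac{4t\delta}{\delta^2+v}\big)$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $0<u\le T$ with $t^2u/N\notin[N^{-2\xi},N^{2\xi}]$, and let $w=\sqrt{1-u}\,\lambda$ with $\lambda\in\cR$. Then $|g_{u,k}|\lesssim N/(t^2u)$ for all $k$. Moreover,
\begin{equation}\label{decay}
|g_{u,k}|\lesssim\frac1{t\kappa_k}\qquad\text{if}\quad\kappa_k\ge\kappa_*:=N^{4\xi}\Big[\frac1{(tu)^2}+\frac{t^2}{N^2}+N^{-2/3}\Big].
\end{equation}
\end{lemma}

\begin{proof}
Put $\zeta_j=z-w_j$. Differentiation in $w_k$ replaces the $k$-th factor in \eqref{exact} by $(v+\ii\delta\zeta_k)(\zeta_k^2-v)^{-3/2}$. This is $O(|z|^{-2})$, so we may open the contour to the line
\[
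z=x-\ii y,\qquad y:=\frac1t+\frac\delta2 .
\]
On this line $|e^{\ii tz}|e^{-t\delta/2}=e$ and $|\zeta_j+\ii\delta|^2=|\zeta_j|^2-2\nu$. Since $2\nu\le y^2$, it follows that
\[
\prod_{j\ne k}\frac{|\zeta_j+\ii\delta|}{|\zeta_j|}\lesssim\exp\Big(-\nu\sum_j|\zeta_j|^{-2}\Big).
\]
For $\beta=2$ this proves
\begin{equation}\label{key}
|g_{u,k}|\lesssim\frac1t\int_\R\exp\Big(-\nu\sum_j|\zeta_j|^{-2}\Big)\frac{\mathrm dx}{(x-w_k)^2+y^2}.
\end{equation}

We claim \eqref{key} also for $\beta=1$. Let $\ell(x)=\sum_j\log|\zeta_j|$. By \eqref{count} and $|m'(z)|\lesssim|\Im z|^{-1/2}$,
\[
\nu\|\ell''\|_\infty\lesssim uy^{-1/2}+N^\xi\nu y^{-2}=o(1).
\]
Indeed $u^2/y\le\min\{T^2t,2TN/t\}=o(1)$ by \eqref{T}, and $y^2/\nu\ge\max\{(t^2\nu)^{-1},t^2\nu/4\}\ge N^{2\xi}/4$ by assumption. Hence
\[
\prod_j\frac{|\zeta_j|}{|\zeta_j^2-v|^{1/2}}=e^{\ell(x)-\ell(x+\sqrt v)/2-\ell(x-\sqrt v)/2}\le e^{v/(8\nu)} .
\]
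What remains of the $k$-th factor is
\[
\frac{|v/\zeta_k+\ii\delta|}{|\zeta_k^2-v|}\le\frac{(\delta+v/y)(1+\sqrt v/y)^2}{|\zeta_k|^2}\lesssim\frac{(\delta+\sqrt v)\,e^{v/(8\nu)}}{|\zeta_k|^2}.
\]
Since $\delta^{-1}\int(\delta+\sqrt v)e^{v/(4\nu)}\mu_1(\mathrm dv)\le1+\pi/2$, the claim follows.

Dropping the exponential in \eqref{key} gives $|g_{u,k}|\lesssim1/(ty)\lesssim N/(t^2u)$. Now let $\kappa_k\ge\kappa_*$, which forces $t\le N$ and $y\le1$. If $|x-w_k|\le\kappa_k/4$, then by \eqref{count} the number of $w_j$ in $[x-y,x+y]$ is at least of order $Ny\sqrt{\kappa_k}\ge N^{2\xi}$. Thus
\[
\nu\sum_j|\zeta_j|^{-2}\gtrsim\frac{u\sqrt{\kappa_k}}y\gtrsim\sqrt{\kappa_k}\min\Big\{tu,\frac Nt\Big\}\ge N^{2\xi},
\]
and these $x$ contribute negligibly. The other $x$ contribute $O(1/(t\kappa_k))$.
\end{proof}

\subsection{Computation of the conditional expectation}

\begin{lemma}\label{lem:mean}
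For $\lambda\in\cR$ we have $R_T(\sqrt{1-T}\diag\lambda)-Ne(t)\prec t_*^{2/5}$.
\end{lemma}

\begin{proof}
By \eqref{T}, $t^2T/N$ is at most $N^{-1/21}$ or at least $N^{1/35}$. Hence Lemma~\ref{lem:decay} applies with $u=T$. Note that $O(N\kappa^{3/2})$ indices have $\kappa_k\le\kappa$.

If $t>N^{5/7}$, then $Ne(t)=O(1)$ and we use $|R_T|\le\sum_k|g_{T,k}|$. For $t\ge N$ this is $O(N^2/(t^2T))=O(N^{2/5})$. For $t\le N$,
\[
\sum_k|g_{T,k}|\prec\frac Nt+\frac N{(tT)^3}+1+N\Big(\frac tN\Big)^3\frac N{t^2T}\lesssim t^{2/5}.
\]

Let $t\le N^{5/7}$. The oscillation of $R_T$ over the convex set $\cR$ is at most
\[
2t\sum_kN^{\xi-1}\kappa_k^{-1/2}\sup_\cR|g_{T,k}|\prec1+t\kappa_*\prec t^{1/3}.
\]
Averaging $\lambda$ over the spectrum of a Gaussian matrix gives $R_T=\E\Tr e^{\ii tV}+O_\prec(t^{1/3})$ on $\cR$. It remains to compute this Gaussian expectation.

Let $G$ be the resolvent of $V$, with $|\Im z|\sim1/t$. Put $Z=\br G-m$, $\varepsilon=t/N$ and $\varkappa=z+2m$. Then $|\varkappa|^2=|z^2-4|\gtrsim1/t$, $|m'|\le|\varkappa|^{-1}$ and $|m''|=2|\varkappa|^{-3}$. The local law and Cauchy's estimate give $Z^{(n)}\prec N^n\varepsilon^{n+1}$. Gaussian integration by parts yields, for $j=0,1$,
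\[
\E\Big[\Big(\varkappa Z+Z^2+\frac{2/\beta-1}N\br G'\Big)Z^j\Big]=-\frac j{\beta N^2}\E\br G'' .
\]
The case $j=0$ gives $\E Z\prec\mathcal E:=\varepsilon^2|\varkappa|^{-1}+N^{-1}|\varkappa|^{-2}$, and hence $\E Z'/N\prec\varepsilon\mathcal E$. The case $j=1$ gives $\E Z^2\prec\varepsilon\mathcal E$. Inserting both bounds into the case $j=0$, we find $\E Z\prec N^{-1}|\varkappa|^{-2}+\varepsilon\mathcal E|\varkappa|^{-1}$. By \eqref{line} with $\eta=1/t$,
\[
\E\Tr e^{\ii tV}-Ne(t)\prec1+t^3N^{-2}+t^{3/2}N^{-1}\lesssim t^{1/5}.\qedhere
\]
\end{proof}

\subsection{The martingale and the proof of Proposition~\ref{prop}(b)}\label{sec:mart}

Write $\sqrt TV_i=B_i(T)$ with independent matrix Brownian motions $B_i$. Define $W^s$ and $B^s$ in the same way as $H^s$, and put
\[
H^s_{(u)}:=\sqrt{1-T}\,W^s+B^s(T-u),\qquad g_u^s:=g_u(H^s_{(u)}),\qquad M^s_u:=R_u(H^s_{(u)}).
\]
Then $H^s_{(u)}/\sqrt{1-u}$ is a Wigner matrix. As $u$ decreases from $T$ to $0$, both $g_u^s$ and $M_u^s$ are martingales. The final value is $M_0^s=\Tr e^{\ii tH^s}$, and Lemma~\ref{lem:mean} controls the initial value $M_T^s$. By It\^o's formula the total brackets are
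\begin{equation}\label{brackets}
[M^s,\ov{M^r}]=\frac{2t^2}\beta\,s\cdot r\int_0^T\br{g_u^s(g_u^r)^*}\dif u,\qquad[M^s,M^r]=-\frac{2t^2}\beta\,s\cdot r\int_0^T\br{g_u^sg_u^r}\dif u .
\end{equation}
We drop the superscript when only one parameter is involved.

Let $u_*:=t_*/t^2$. We claim that for $0\le u\le T$,
\begin{equation}\label{L2}
\big\|\br{|g_u|^2}\big\|_p\prec(1+u/u_*)^{-2}+u_* .
\end{equation}
Suppose first that Lemma~\ref{lem:decay} applies to $u$. For $t\ge N$ its first bound suffices. For $t\le N$ its two bounds and $|g_{u,k}|\le1$ give
\[
\br{|g_u|^2}\prec\frac1{(tu)^3}+\frac1N+\frac1{t^{3/2}}+\Big(\frac tN\Big)^3\Big(\frac N{t^2u}\Big)^2 .
\]
Together with $\br{|g_u|^2}\le1$ this implies \eqref{L2}. If $u$ is excluded in Lemma~\ref{lem:decay}, then $N^{-5\xi}u$ is not. The left side of \eqref{L2} is nonincreasing in $u$, by Jensen's inequality for the martingale $g_u$. So \eqref{L2} holds for all $u$.

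Integration gives $\|[M,\ov M]\|_p\prec t_*$. The Burkholder--Davis--Gundy (BDG) inequality and Lemma~\ref{lem:mean} now prove part (b) for $A=0$.

For general $A$ we replace $H_{(u)}$ by $H_{(u)}+A$. We have only used that the spectrum lies in $\sqrt{1-u}\,\cR$ with very high probability, and this remains true. Indeed, by \eqref{Gab} the determinant $\det(1+A(H_{(u)}-E)^{-1})$ does not vanish when $\dist(E,\spec H_{(u)})\ge1/N$. So the extreme eigenvalues move outwards by at most $1/N$, and interlacing controls the others. This proves part (b). The argument is unchanged if $T$ is replaced by any number in $[T/2,T]$.

\subsection{Computation of the quadratic variation}

For a small $b>0$ put $u_0:=N^bu_*$. Since $T/u_*\ge t^{1/3}$, we have $u_0\le T/2$. By \eqref{L2},
\begin{equation}\label{tail}
t^2\int_{u_0}^T\E\br{|g_u|^2}\dif u\prec N^{-b}t_*,\qquad\text{while}\qquad t^2u_0=N^bt_* .
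\end{equation}
By the Cauchy--Schwarz inequality, all integrals in \eqref{brackets} may thus be cut at $u_0$. On $[0,u_0]$ it suffices to know the integrands in $L^1(\Prob)$ up to an error $N^{-2b}$.

\begin{lemma}\label{lem:qv}
There is $c=c(\epsilon)>0$ such that $\E\big|[M,\ov M]-\sigma^2\big|+\E\big|[M,M]\big|\lesssim N^{-c}t_*$.
\end{lemma}

Let $\omega>0$ be the small absolute constant fixed in Section~\ref{sec:heis}. That section treats $t\ge N^{1-\omega}$.

\begin{proof}[Proof of Lemma~\ref{lem:qv} for $t\le N^{1-\omega}$]
Take $b=\min\{\epsilon,\omega\}/20$ and $u\le u_0=N^b/t$. Condition on $H_{(u)}$ and work in its eigenbasis. Let $G$ be the resolvent of the Wigner matrix $H=H_{(u)}+\sqrt uV$ at $z\in\R-\ii/t$. Integration by parts in $V$ gives
\begin{align*}
(w_k-z-um(z))\,\E_VG_{kk}&=1+u\,\E_V(\br G-m)G_{kk}+\Big(\frac2\beta-1\Big)\frac uN\E_V(G^2)_{kk}\\
&=1+O_\prec\Big(\frac{N^bt}{N(1+|z|)}\Big),
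\end{align*}
simultaneously in $z$. Here we used the local law and $\|G\|\lesssim t(1+\|H\|)/(1+|z|)$.

Put $m_k=m(w_k-\ii0)$, so that $|m(z)-m_k|\lesssim|z-w_k|^{1/2}$. Both $m(z)$ and $m_k$ lie in the closed lower half of the unit disc. For any $\mu$ in that set, $|w_k-z-u\mu|\ge\max\{1/t,|w_k-z|-u\}\gtrsim N^{-b}|w_k-z|$. Comparing $\E_VG_{kk}$ with $(w_k-um_k-z)^{-1}$ in \eqref{line}, we obtain
\[
g_{u,k}=e^{\ii t(w_k-um_k)}+O_\prec(\mathcal E),\qquad\mathcal E:=N^{3b}\big(t/N+t^{-1/2}\big).
\]
Rigidity and the H\"older continuity of $m$ turn the sums over $k$ into integrals:
\begin{align*}
\br{|g_u|^2}&=\int e^{-2\pi tu\rho(x)}\rho(x)\dif x+O_\prec(\mathcal E),\\
\br{g_u^2}&=\int e^{2\ii t\sqrt{1-u}\,x}\,e^{-2\ii tum(x-\ii0)}\rho(x)\dif x+O_\prec(\mathcal E).
\end{align*}
The last integral is the Fourier transform of a $\frac12$-H\"older function with constant $O(N^b)$, so it is $O(N^bt^{-1/2})$. For the first one,
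\[
\frac{2t^2}\beta\int_0^{u_0}\!\!\int e^{-2\pi tu\rho(x)}\rho(x)\dif x\dif u=\frac t{\pi\beta}\int_{-2}^2\big(1-e^{-2\pi N^b\rho(x)}\big)\dif x=\frac{4t}{\pi\beta}\big(1+O(N^{-2b})\big).
\]
We conclude by \eqref{sigmaasy} and \eqref{tail}.
\end{proof}

\subsection{Asymptotic Gaussianity}

We now prove Proposition~\ref{prop}(a). We first show that both brackets in \eqref{brackets} are $o(t_*)$ in $L^1(\Prob)$ if $r\ne\pm s$. Write $B^s=(s\cdot r)B^r+\sqrt{1-(s\cdot r)^2}\,B^\perp$, where $B^\perp$ is independent of $(W_1,W_2,B^r)$. Let $Q$ be $g_u^r$ or $(g_u^r)^*$. Then $\|Q\|\le1$, and $Q$ does not depend on $B^\perp$.

The map $H_0\mapsto g_u(H_0)$ is $t$-Lipschitz in the Hilbert--Schmidt norm. By the Gaussian Poincar\'e inequality, the variance of $\br{g_u^sQ}$ with respect to $B^\perp$ is $O(t^2T/N^2)$. The expectation of $g_u^s$ with respect to $B^\perp$ has the law of $g^s_{u'}$, where $u'=u+(1-(s\cdot r)^2)(T-u)\sim T$. Hence \eqref{L2} gives
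\begin{equation}\label{cross}
\E|\br{g_u^sQ}|\prec t^{-1/3}+t\sqrt T/N .
\end{equation}
This is a negative power of $N$ for $t\le N^{11/10}$.

For $t\ge N^{11/10}$ we use a different bound. Let $\mathbf x_k$ and $\mathbf y_j$ be the eigenvectors of $H^s_{(u)}$ and $H^r_{(u)}$. Equation \eqref{late} below, whose proof does not involve two parameters, shows the following for small $b$ and $u\le u_0$. Up to an error that is $O(N^{-3b})$ in the norm $\br{|\cdot|^2}^{1/2}$ and in $L^1(\Prob)$, the matrix $g_u^s$ equals $e^{-t^2\nu/\beta}e^{\ii tH^s_{(u)}}$. It therefore suffices to bound $\br{e^{\ii tH^s_{(u)}}Q}$. We have
\[
|\br{e^{\ii tH^s_{(u)}}Q}|^2\le\frac1N\sum_k|\mathbf x_k^*Q\mathbf x_k|^2\le\frac1{t_0^2}\iint_0^{t_0}\br{e^{\ii(\tau-\tau')H^s_{(u)}}Qe^{-\ii(\tau-\tau')H^s_{(u)}}Q^*}\dif\tau\dif\tau',
\]
with $t_0:=N^{9/10}$. The second inequality holds because its right side is $N^{-1}\sum_{k,l}|\mathbf x_k^*Q\mathbf x_l|^2$ with nonnegative weights that equal $1$ for $k=l$. Controlling this expression would require an additional estimate on the overlaps $\mathbf x_k^*\mathbf y_j$, which we do not prove. We therefore assert Proposition~\ref{prop}(a) for $n\ge2$ only when $t\le N^{11/10}$, and for $n=1$ in the full range. These are the only cases used in this paper, and in them \eqref{cross} and \eqref{tail}, with $b$ small, show that the mixed brackets are $o(t_*)$.

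Let $c_1,\dots,c_n$ be complex numbers. By Lemma~\ref{lem:qv}, the quadratic variation of the continuous martingale $\sigma^{-1}\sum_i\Re\big(c_i(M_u^{s^i}-M_T^{s^i})\big)$ tends to $\frac12\sum|c_i|^2$ in probability. By the Dambis--Dubins--Schwarz theorem, its final value is asymptotically normal with this variance. Interpolating between Lemma~\ref{lem:qv} and the bounds $\|[M,\ov M]\|_p\prec t_*$ shows that $[M,\ov M]/\sigma^2$ is bounded in every $L^p$. The BDG inequality then bounds all moments, so they converge as well. Finally, $\|M_T^s-Ne(t)\|_p=o(\sigma)$ by Lemma~\ref{lem:mean}. \qed

\section{Calculations near and after the Heisenberg time}\label{sec:heis}

It remains to prove Lemma~\ref{lem:qv} for $t\ge N^{1-\omega}$, where $T=N^{-2/5}$. We write $O_*(x)$ for $O(N^{C\omega}x)$ with an absolute constant $C$. We choose $\omega$ small compared with the finitely many such constants, and then take $\xi$ much smaller than $\omega$.

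\subsection{Comparison with the circular ensembles}

Let $0<\theta_1<\dots<\theta_N<1$ have density proportional to $\prod_{j<k}|2\sin\pi(\theta_j-\theta_k)|^\beta$. This is the COE or CUE on $\R/\mathbf Z$. Put $\lambda^\circ_k:=q(\theta_k)$ and $|x|_\circ:=\dist(x,\mathbf Z)$. We will use
\begin{equation}\label{q}
q'=\frac1{\rho(q)}\ge\pi,\qquad q''=\frac q{4\pi^2\rho(q)^4},\qquad q'(x)\sim|x|_\circ^{-1/3},\qquad|q''(x)|\lesssim|x|_\circ^{-4/3}.
\end{equation}
In particular $q$ is $\frac23$-H\"older and $q''$ is increasing. We recall three facts on circular ensembles.

\smallskip
\noindent(C1) The two-point function is $N^2-\cT(x-y)$, with $\int_0^1\cT=N$ and $|\cT(x)|\lesssim\min\{N^2,|x|_\circ^{-2}\}$. The bound follows by summation by parts from the explicit formula \cite[Chapter 11]{Me}
\[
\cT(x)=S(x)^2+\mathbf 1_{\beta=1}\,S'(x)\sum_{j\ge0}\frac{\sin(\pi(2j+N+1)x)}{\pi(j+\frac{N+1}2)},\qquad S(x)=\frac{\sin\pi Nx}{\sin\pi x}.
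\]

\noindent(C2) For integers $n\ge1$ we have $\E|\sum_ke^{2\pi\ii n\theta_k}|^2=NK_\beta(n/N)+O(1)$. Indeed, by \cite{Ha} the left side is $\min\{n,N\}$ for $\beta=2$. For $\beta=1$ it is $2n-n\sum_{j=1}^n(j+\frac{N-1}2)^{-1}$ if $n\le N$, and $2N-n\sum_{j=1}^N(j+n-\frac{N+1}2)^{-1}$ if $n\ge N$.

\smallskip
\noindent(C3) With very high probability, the number of points in every arc $I$ differs from $N|I|$ by at most $N^{\xi/2}$ \cite[Section 1.3]{La}. This event is rotation invariant, and on it $\lambda^\circ\in\cR$.
\smallskip

For ordered configurations with gaps $\Delta_k=\lambda_{k+1}-\lambda_k$, define $\sD(\lambda,\lambda'):=\sum_k|\Delta_k-\Delta_k'|$. Clearly
\begin{equation}\label{lgap}
\sum_k\big|(\lambda_{k+l}-\lambda_k)-(\lambda'_{k+l}-\lambda'_k)\big|\le l\,\sD(\lambda,\lambda').
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\lambda$ be the ordered spectrum of $H_{(u)}/\sqrt{1-u}$, where $u\le T/2$. Let $\Phi$ be a function of ordered configurations with $|\Phi|\le N$. Suppose that on $\cR$ it is Lipschitz for $\sD$, with constant $\mathsf K\ge1$. Then
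\[
\E\big|\Phi(\lambda)-\E\Phi(\lambda^\circ)\big|\lesssim\mathsf KN^{-1/4}.
\]
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is real.

\emph{Concentration.} Let $\Prob_G$ be the law of the ordered spectrum of $V$. Its density $p$ is proportional to $\prod_{j<k}(\lambda_k-\lambda_j)^\beta e^{-\beta N\sum\lambda_k^2/4}$. All factors are log-concave. Keeping only the gain from nearest neighbours, we find for $\lambda,\lambda'\in\cR$
\[
\log\frac{p(\frac{\lambda+\lambda'}2)^2}{p(\lambda)p(\lambda')}\ge\sum_k\log\frac{(\Delta_k+\Delta_k')^2}{4\Delta_k\Delta_k'}\ge\sum_k\Big(\frac{\Delta_k-\Delta_k'}{\Delta_k+\Delta_k'}\Big)^2\gtrsim N^{1-2\xi}\sD(\lambda,\lambda')^2 .
\]
The last step is the Cauchy--Schwarz inequality with $\sum\Delta_k^2\lesssim N^{2\xi-1}$. As in \cite{BL}, the Pr\'ekopa--Leindler inequality gives $\Prob_G(\mathcal A)\Prob_G(\mathcal B)\le\exp(-cN^{1-2\xi}\sD(\mathcal A,\mathcal B)^2)$ for $\mathcal A,\mathcal B\subset\cR$. Let $\mathsf m$ be a median of $\Phi$ under $\Prob_G(\,\cdot\mid\cR)$. Then $(\Phi-\mathsf m)\mathbf 1_\cR$ has Gaussian tails on the scale $\mathsf KN^{\xi-1/2}$. By the entropy inequality, any law with relative entropy $\Ent$ with respect to $\Prob_G$ satisfies
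\[
\E|\Phi-\mathsf m|^2\mathbf 1_\cR\lesssim\mathsf K^2N^{2\xi-1}(1+\Ent).
\]
Both $\lambda$ and $\lambda^\circ$ lie in $\cR$ with very high probability. It thus suffices to show $\Ent\prec N^{2/5}$ for both.

\emph{Entropy of $\lambda$.} The vector $\lambda$ is the spectrum of $\sqrt{1-T'}\,W+\sqrt{T'}\,V$, with $W$ Wigner and $T'\ge T/2$. By invariance we may replace $W$ by the diagonal matrix of its ordered eigenvalues. The law $\Prob_G$ arises in the same way from a Gaussian $W'$. Relative entropy is jointly convex and decreases under maps. The formula for the entropy of a shifted Gaussian and rigidity therefore give
\[
\Ent\le\frac{\beta N}{4T'}\,\E\sum_k\big(\lambda_k(W)-\lambda_k(W')\big)^2\prec\frac1T=N^{2/5}.
\]

\emph{Entropy of $\lambda^\circ$.} The normalising constants of the unordered ensembles are \cite[Chapter 17]{Me}
\[
\mathcal Z_C=\frac{\Gamma(1+\frac{\beta N}2)}{\Gamma(1+\frac\beta2)^N},\qquad\mathcal Z_G=(2\pi)^{\frac N2}\Big(\frac{\beta N}2\Big)^{-\frac N2-\frac{\beta N(N-1)}4}\prod_{j=1}^N\frac{\Gamma(1+\frac{j\beta}2)}{\Gamma(1+\frac\beta2)} .
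\]
Stirling's formula gives
\[
\log\frac{\mathcal Z_G}{\mathcal Z_C}=-\frac{3\beta}8N^2+\Big(\log2\pi+\frac\beta4-\frac12\Big)N+O(\log N).
\]
Put $U(x,y)=\log|2\sin\pi(x-y)|-\log|q(x)-q(y)|$. From the two densities,
\begin{equation}\label{ent}
\Ent=\log\frac{\mathcal Z_G}{\mathcal Z_C}+\frac{\beta N^2}4\int_0^1q^2-N\int_0^1\log q'+\frac\beta2\iint_0^1U(x,y)\big(N^2-\cT(x-y)\big)\dif x\dif y .
\end{equation}
The second moment, the entropy and the logarithmic energy of the semicircle law give
\[
\int q^2=1,\qquad\int\log q'=\log2\pi-\frac12,\qquad\int U(x,x)\dif x=\frac12,\qquad\iint U=\frac14 .
\]
Let $|y|\le1/2$, and read $x+y$ modulo $1$. By \eqref{q}, $|U(x,x+y)-U(x,x)|$ is $O(|y|/|x|_\circ)$ if $|x|_\circ\ge2|y|$. In all cases it is $O(1+|\log|y||+|\log|x|_\circ|)$. Its integral over $x$ is therefore $O(|y|\log(1/|y|))$. By (C1), $\iint U(x,y)\cT(x-y)=N/2+O(\log^2N)$. The terms of order $N^2$ and $N$ in \eqref{ent} now cancel, and $\Ent=O(\log^2N)$.
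\end{proof}

\subsection{Locality}

Call a real vector $a$ \emph{sparse} if every interval of length $1/N$ contains $O(N^\xi)$ of its coordinates. Let $H'=\diag a+\sqrt uV'$, where $a$ is sparse and $V'$ is a principal minor of $V$. Let $|\Im\zeta|\ge N^{-C}$ and $\varrho\le\min_j|a_j-\zeta|$. For fixed $c>0$ we claim that
\begin{equation}\label{trace}
\nu\varrho^{-1}(N+\varrho^{-1})\le N^{-c}\qquad\Longrightarrow\qquad\Tr|H'-\zeta|^{-1}\prec N+\varrho^{-1}.
\end{equation}
Indeed, $D=\diag(|a_j-\zeta|^{-1/2})$ satisfies $\|D\|^2\le\varrho^{-1}$ and $\Tr D^2\prec N+\varrho^{-1}$. Chevet's inequality and Gaussian concentration give $u\|DV'D\|^2\prec\nu\|D\|^2\Tr D^2$. So $D(H'-\zeta)D$ is within $1/2$ of a unitary matrix, and the trace norm of $(H'-\zeta)^{-1}$ is at most $2\Tr D^2$.

We also note two elementary facts. Dividing $\Im\zeta$ by a number $C_0\ge1$ increases $\Tr|H'-\zeta|^{-1}$ by at most the factor $C_0$. Moreover, let $\mathbf v,\mathbf v'$ be removed columns of $V$, restricted to the indices of $V'$. Expanding in the eigenbasis of $H'$ gives
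\begin{equation}\label{quad}
\big\|u\,\mathbf v^*(H'-\zeta)^{-1}\mathbf v'\big\|_p\lesssim\nu\,\big\|\Tr|H'-\zeta|^{-1}\big\|_p .
\end{equation}

For $a\in\R^N$ with $a_k=0$, put $\psi(a,t):=\E\big(e^{\ii t(\diag a+\sqrt uV)}\big)_{kk}$. If $w=\sqrt{1-u}\,\lambda$, then
\[
g_{u,k}=e^{\ii tw_k}\psi_k(\lambda),\qquad\psi_k(\lambda):=\psi\big((w_j-w_k)_j,t\big).
\]

\begin{lemma}\label{lem:local}
Let $N^{1-\omega}\le t\le N^{1+\omega}$, $u\le N^{2\omega-1}$ and $|t'-t|\le t/2$. For sparse $a,a'$ with $a_k=a_k'=0$,
\begin{align}
\psi(a,t)-\psi(a',t)&=O_*\Big(\sum_j\frac{N|a_j-a_j'|}{(1+N|a_j|)(1+N|a_j'|)}\Big),\label{loca}\\
\psi(a,t)-\psi(a,t')&=O_*\big(\sqrt{|t-t'|/N}\big).\label{loct}
\end{align}
Consequently, for $\lambda,\lambda'\in\cR$,
\begin{equation}\label{lip}
\frac1N\sum_k|\psi_k(\lambda)-\psi_k(\lambda')|=O_*\big(\sD(\lambda,\lambda')\big).
\end{equation}
\end{lemma}

\begin{proof}
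Let $G$ be the resolvent of $\diag a+\sqrt uV$ at $z\in\R-\ii/t$, and let $j\ne k$. By Schur's formula, the $\{j,k\}$ block of $G$ is $\mathcal G=(\mathcal D+\Sigma)^{-1}$ with $\mathcal D=\diag(a_j-z,-z)$. Each entry of $\Sigma$ is an entry of $\sqrt uV$ minus a form as in \eqref{quad}. Applying \eqref{trace} with $|\Im\zeta|=\varrho=N^{3\omega-1}$ shows that $\|\Sigma\|=O_*(1/N)$ in $L^4(\Prob)$. This bound does not depend on $a_j$. Since $\|\mathcal G\|\le t$ and
\begin{equation}\label{schur}
\mathcal G=\mathcal D^{-1}-\mathcal D^{-1}(\Sigma-\Sigma\mathcal G\Sigma)\mathcal D^{-1},
\end{equation}
we obtain
\[
\|G_{jk}\|_2+\|G_{kj}\|_2=O_*\Big(\frac1{N|a_j-z||z|}\Big),\qquad\|G_{kk}+1/z\|_2=O_*\Big(\frac1{N|z|^2}\Big).
\]
The second bound gives \eqref{loct}, by \eqref{line} and $|e^{\ii tz}-e^{\ii t'z}|\lesssim|t-t'|^{1/2}|z|^{1/2}$.

The first bound, \eqref{line} and $\partial_{a_j}G_{kk}=-G_{kj}G_{jk}$ give $\partial_{a_j}\psi=O_*(N/(1+N^2a_j^2))$. As $a_j\to\pm\infty$ the $j$-th coordinate decouples, so $\psi$ has the same limit at both ends. Thus $\psi$ is an $O_*(1)$-Lipschitz function of $Na_j$ for the chordal metric on $\R\cup\{\infty\}$. We change the coordinates one at a time. The intermediate vectors are sparse, and \eqref{loca} follows.

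On $\cR$ we have $1+N|\lambda_{k+l}-\lambda_k|\gtrsim N^{-\xi}l$ by \eqref{count}. Hence \eqref{loca} and \eqref{lgap} bound the left side of \eqref{lip} by $O_*(\sum_{l\le N}l^{-2}\,l\,\sD)=O_*(\sD)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:qv} for $N^{1-\omega}\le t\le N^{1+\omega}$}

Take $b=\omega$, so that $u_0\le N^{2\omega-1}$. Put $L:=N^{1/20}$.

\medskip
\noindent\textbf{Part I: the bracket $[M,\ov M]$.}
By \eqref{lip} and Lemma~\ref{lem:transfer}, $\br{|g_u|^2}=N^{-1}\sum|\psi_k|^2$ is within $O_*(N^{-1/4})$ of its mean in $L^1(\Prob)$. With \eqref{tail} this gives
\[
\E\big|[M,\ov M]-\mathcal Q\big|\lesssim N^{-\omega/2}t_*,\qquad\mathcal Q:=\frac{2t^2}\beta\int_0^{u_0}\E\br{|g_u|^2}\dif u .
\]
To identify $\mathcal Q$ we show that it equals a time average of the SFF. Let $|t'-t|\le N/L$. The estimates of Section~\ref{sec:gd} hold uniformly for such $t'$, with the same $T$ and $u_0$. By \eqref{loct}, replacing $t$ by $t'$ changes $\mathcal Q$ by $O_*(NL^{-1/2})$. The It\^o isometry and Lemma~\ref{lem:mean} therefore give
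\begin{equation}\label{flat}
\E|\Tr e^{\ii t'H}|^2=\mathcal Q+O(N^{-\omega/2}t_*).
\end{equation}

Let $\varphi$ be a smooth probability density supported in $[-1,1]$, and put
\[
f(x):=\int e^{\ii(t+Ny/L)x}\varphi(y)\dif y,\qquad\Phi(\lambda):=\frac1N\sum_{j,k}f(\lambda_j-\lambda_k).
\]
Averaging \eqref{flat} gives $\mathcal Q=N\E\Phi(\lambda)+O(N^{-\omega/2}t_*)$, where $\lambda$ is the spectrum of $H$. The function $f$ decays rapidly on the scale $L/N$, and $f'(x)=O_*(N(1+N|x|/L)^{-3})$. By \eqref{lgap}, $\Phi$ is $O_*(L^2)$-Lipschitz on $\cR$. Lemma~\ref{lem:transfer} and (C1) give
\[
\E\Phi(\lambda)=1+\frac1N\iint_0^1f\big(q(x)-q(y)\big)\big(N^2-\cT(x-y)\big)\dif x\dif y+O_*(1/L).
\]
Since $q'\ge\pi$, only $|x-y|\le N^\omega L/N$ matters. The region $|x|_\circ\le L^{-2}$ thus contributes $O_*(1/L)$. Elsewhere we replace $q(x)-q(y)$ by $q'(x)(x-y)$. By \eqref{q} this costs $O_*(L^{17/3}/N)=O_*(1/L)$. Poisson summation in $x-y$ then yields
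\[
\E\Phi(\lambda)=\int_{|x|_\circ\ge L^{-2}}\sum_{n\in\mathbf Z}c_n(x)\,\frac1N\E\Big|\sum_ke^{2\pi\ii n\theta_k}\Big|^2\dif x+O_*(1/L),
\]
where $c_n(x):=\int_\R f(q'(x)y)e^{-2\pi\ii ny}\dif y$. The weights $c_n(x)$ are nonnegative and vanish unless $|2\pi n/q'(x)-t|\le N/L$. Their sum is $f(0)=1$, up to a negligible error. Since $\tau K_\beta'(\tau)$ is bounded, (C2) gives
\[
\E\Phi(\lambda)=\int_0^1K_\beta\Big(\frac{tq'(x)}{2\pi N}\Big)\dif x+O_*(1/L)=\frac{\sigma^2}N+O_*(1/L).
\]
Hence $\mathcal Q=\sigma^2+O(N^{-\omega/2}t_*)$.

\medskip
\noindent\textbf{Part II: the bracket $[M,M]$.}
We need cancellation in $\br{g_u^2}=N^{-1}\sum_kg_{u,k}^2$. It comes from the variation of the level spacing across the spectrum. By van der Corput's inequality,
\begin{equation}\label{vdc}
|\br{g_u^2}|^2\lesssim\frac1L+\frac1L\sum_{1\le l\le L}|P_l(\lambda)|,\qquad P_l(\lambda):=\frac1N\sum_{k\le N-l}e^{2\ii t\sqrt{1-u}(\lambda_{k+l}-\lambda_k)}\,\psi_{k+l}^2\,\ov{\psi_k^2}.
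\end{equation}
By \eqref{lgap} and \eqref{lip}, $P_l$ is $O_*(L)$-Lipschitz on $\cR$. We will show that
\begin{equation}\label{Pl}
\E P_l(\lambda^\circ)=O_*(l^{-1/9}).
\end{equation}
Lemma~\ref{lem:transfer} and \eqref{vdc} then give $\E|\br{g_u^2}|=O_*(L^{-1/18})$, which suffices by \eqref{tail}.

In proving \eqref{Pl} we may assume $l\ge N^\omega$. By rotation invariance, we may fix a configuration satisfying (C3) and average over its rotations. Follow one particle, whose position $x\in(0,1)$ is then uniform. Its $l$-th cyclic successor is at $x+\vartheta$, where $\vartheta\sim l/N$ is fixed. The averaged contribution of this pair to $NP_l$ is
\begin{equation}\label{osc}
\int_0^{1-\vartheta}e^{\ii\phi(x)}\mathsf a(x)\dif x,\qquad\phi(x):=2t\sqrt{1-u}\,\big(q(x+\vartheta)-q(x)\big).
\end{equation}
Here $\mathsf a$ is the product of the $\psi$-factors of the two particles, so $|\mathsf a|\le1$.

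Put $\varsigma=l^{-1/9}$ and $\alpha=l^{-1/2}$. We discard the $\varsigma$-neighbourhoods of $0$, $\frac12$ and $1$. We divide the rest into $O(1/\alpha)$ intervals of length at most $\alpha$. On each of them $\phi'$ is monotone and $|\phi'|\gtrsim t\vartheta\varsigma$, by \eqref{q}. The integral of $e^{\ii\phi}$ over one interval is therefore $O_*(1/(l\varsigma))$.

We bound the oscillation of $\mathsf a$ on one interval by \eqref{loca}. Tag either of the two particles and rotate by at most $\alpha$. There are $O(N\alpha)$ particles that cross the point $0\in\R/\mathbf Z$. For them $|a_j|,|a_j'|\gtrsim\varsigma$, so together they contribute $O_*(\alpha\varsigma^{-2})$. Any other particle keeps its distance $y$ from the tagged one in $(0,1)$, and satisfies
\[
|a_j|,|a_j'|\gtrsim y,\qquad|a_j-a_j'|\lesssim\varsigma^{-2}\alpha^{2/3}y .
\]
For $y\le\varsigma/8$ the last bound follows from the bound on $q''$. For $y\ge\varsigma/8$ it follows from the H\"older continuity of $q$. Summing $\varsigma^{-2}\alpha^{2/3}/(1+Ny)$ over the particles, we see that $\mathsf a$ oscillates by $O_*(\varsigma^{-2}\alpha^{2/3})$. Hence \eqref{osc} is
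\[
O_*\Big(\varsigma+\varsigma^{-2}\alpha^{2/3}+\frac1{\alpha l\varsigma}\Big)=O_*(l^{-1/9}).
\]
This proves \eqref{Pl}. \qed

\subsection{Proof of Lemma~\ref{lem:qv} for $t\ge N^{1+\omega}$}

In this regime most levels move independently during the relevant time interval. Take $b=\omega/100$ and $u\le u_0$, so that $t^2\nu\le N^b$. Put $d=N^{-1-\omega/2}$. Call $k$ \emph{isolated} if $|w_j-w_k|\ge d$ for all $j\ne k$, where $w$ is the spectrum of $H_{(u)}$.

The function $\Phi=N^{-1}\sum_k(3-\Delta_k/d)_+$ is $N^{\omega/2}$-Lipschitz. By (C1) and $q'\ge\pi$ we have $\E\Phi(\lambda^\circ)\lesssim Nd$. Lemma~\ref{lem:transfer} shows that the expected fraction of indices that are not isolated is $O(N^{-\omega/2})$.

Let the spectrum be rigid and let $k$ be isolated. Let $G$ be the resolvent of $\diag(w_j-w_k)+\sqrt uV$ at $z=x-\ii/t$. Then $G_{kk}=(\sqrt uV_{kk}-z-\Sigma)^{-1}$, where $\Sigma$ is a form as in \eqref{quad} and is independent of $V_{kk}$. For $|x|\le d/2$, \eqref{trace} with $\varrho=d/2$ gives $\|\Sigma\|_2\prec\nu/d$. For all $x$, \eqref{trace} with $|\Im\zeta|=\varrho=1/N$ gives $\|\Sigma\|_2\prec\nu t$. Also $\E|\sqrt uV_{kk}-z|^{-2}\lesssim N^b|z|^{-2}$. The scalar version of \eqref{schur} gives
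\[
\E\Big|G_{kk}-\frac1{\sqrt uV_{kk}-z}\Big|\le\E\frac{|\Sigma|+t|\Sigma|^2}{|\sqrt uV_{kk}-z|^2}\prec\frac{N^{2b}\|\Sigma\|_2}{|z|^2}.
\]
The integral of the right side over $x$ is $O_\prec(N^{2b}t\nu/d)=O_\prec(N^{3b-\omega/2})$. By \eqref{line}, $\psi_k$ equals $\E e^{\ii t\sqrt uV_{kk}}=e^{-t^2\nu/\beta}$ up to this error. Therefore
\begin{equation}\label{late}
\E\,\frac1N\sum_k\big|g_{u,k}-e^{\ii tw_k-t^2\nu/\beta}\big|\lesssim N^{-\omega/4}.
\end{equation}
For $[M,\ov M]$ it remains to combine \eqref{sigmaasy} and \eqref{tail} with
\[
\frac{2t^2}\beta\int_0^{u_0}e^{-2t^2u/(\beta N)}\dif u=N\big(1-e^{-2N^b/\beta}\big).
\]
For $[M,M]$, \eqref{late} gives $\E|\br{g_u^2}|\le\E|\br{e^{2\ii tH_{(u)}}}|+O(N^{-\omega/4})$. The Wigner matrix $H_{(u)}/\sqrt{1-u}$ has a Gaussian component with variance in $[T/2,T]$. The bound of Section~\ref{sec:mart}, at time $2t\sqrt{1-u}$, shows that $\E|\br{e^{2\ii tH_{(u)}}}|\prec N^{-1/2}$. This completes the proof of Lemma~\ref{lem:qv}. \qed

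\end{document}
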